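# Julia sets of positive area with small hyperbolic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\delta_0\approx 1.08$ be the Hausdorff dimension of the Julia set of $z^2+1/4$. For every $\delta>\delta_0$ we construct a polynomial whose Julia set has positive area and hyperbolic dimension less than $\delta$. The same bound holds for the critical exponent of the Poincaré series. The construction uses a nearly parabolic fixed point of a twisted renormalization, in which every step of the dynamics descends a fraction of a renormalization level.

## 1. Introduction

The hyperbolic dimension $\mathrm{HD}_{\rm hyp}(J)$ of a Julia set, introduced by Shishikura [Sh2], is the supremum of the dimensions of its expanding invariant subsets. It is also the least exponent of a conformal measure on $J$ [DU], [P]. For a long time it agreed with the Hausdorff dimension in all rational examples where the two could be compared. After Buff and Chéritat [BC] discovered polynomial Julia sets of positive area, Avila and Lyubich [AL2], [AL3] produced Feigenbaum Julia sets of positive area with $\mathrm{HD}_{\rm hyp}(J)<2$.

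That inequality comes from perturbing an estimate at the exponent $2$, and it leaves open the size of the gap: *how small can the hyperbolic dimension of a Julia set of positive area be?* We know of no explicit bound below $2$ in the literature. In this paper we bring it close to $1$. Let
$$q(z)=z^2+1/4,\qquad \delta_0=\mathrm{HD}(J(q)).$$
McMullen's computation [Mc2] gives $\delta_0\approx1.0812$, and Havard and Zinsmeister [HZ] give the bound $\delta_0<1.295$.

**Theorem 1.1.** *For every $\delta>\delta_0$ there is a polynomial $f$ with $\operatorname{area}J(f)>0$ and $\mathrm{HD}_{\rm hyp}(J(f))<\delta$.*

The hyperbolic dimension is bounded above by the critical exponent $\delta_{\rm cr}$ of the Poincaré series (see §2.2). Given $\delta\in(\delta_0,2)$ and $\kappa>1$, we construct in §5 a polynomial $f_{\delta,\kappa}$. Theorem 1.1 follows from two properties of this polynomial.

**Theorem 1.2.** *$\delta_{\rm cr}(f_{\delta,\kappa})\le\kappa\delta$.*

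**Theorem 1.3.** *The Julia set of $f_{\delta,\kappa}$ is a Cantor set of positive area.*

Both come from a single estimate, Proposition 4.1. Informally, the mechanism is as follows. We solve a functional equation
$$\lambda g(z)=g^{M}\big(\lambda g^{T+1}(\lambda z)\big),$$
where $g$ is close to $q$ and its critical point escapes in time $T$. Then we arrange $p=T+M$ copies of $g$ in a spiral: each copy is mapped to the next one, and the last is mapped to a small neighborhood of the first critical point. The equation makes the spiral continue to infinite depth. An orbit descends as long as it follows $g$, and climbs back when it escapes. Most of the orbits that climb back land deep in the parabolic cusp, where quick escape is possible only along a thin channel.

*Remarks.* (1) A polynomial whose Julia set has positive area satisfies $\delta_{\rm cr}\ge1$ (Lemma 2.1). So the infimum of $\delta_{\rm cr}$ over such polynomials lies in $[1,\delta_0]$. We do not determine its exact value, and in particular we do not know whether it equals $1$.

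(2) The technique of bounding truncated Poincaré series in terms of themselves, through the scaling invariance of a renormalization fixed point, is due to Avila and Lyubich [AL1], [AL2]. That several quadratic critical points can sustain bounded geometry was shown by Świątek and Vargas [SV]. The use of high powers of a lemniscate polynomial in §5 follows Lindsey and Younsi [LY]; see also [BL] for approximation with control of critical values.

(3) Our polynomials have very large degree. In degrees two and three, Cantor Julia sets have zero area; see [BH] and the survey [FV].

## 2. Basic concepts

### 2.1. Notations

The disk with center $z$ and radius $r$ is $\mathbb D_r(z)$, and $\mathbb D_r=\mathbb D_r(0)$. The filled Julia set of $f$ is $K(f)$. The constants $C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend at most on $\delta$, unless we say otherwise. A constant $C_T$ may also depend on $T$. A domain *has size $r$* if it lies between two disks centered at $0$ with radii $\asymp r$.

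A formula $\log u=v+O(1)$ refers to a branch of the logarithm that is continuous in all variables and parameters. Thus it also bounds $\arg u$.

### 2.2. Poincaré series

For a polynomial $f$ let
$$\Xi_\delta(z)=\sum_{n\ge0}\ \sum_{f^n(w)=z}|(f^n)'(w)|^{-\delta}.$$
Take $z$ in the basin of infinity and off the critical orbits. The *critical exponent* $\delta_{\rm cr}(f)$ is the infimum of those $\delta$ for which $\Xi_\delta(z)<\infty$. By Koebe's theorem it does not depend on $z$.

**Lemma 2.1.** *We have $\mathrm{HD}_{\rm hyp}(J(f))\le\delta_{\rm cr}(f)$. If $\operatorname{area}J(f)>0$, then $\delta_{\rm cr}(f)\ge1$.*

*Proof.* Let $E$ be an expanding invariant set. There is $r>0$ such that, for all $x\in E$ and all $n$, the branch of $f^{-n}$ taking $f^n(x)$ to $x$ is defined on $\mathbb D_{2r}(f^n(x))$. The disk $\mathbb D_r(f^n(x))$ contains a preimage of $z$ of bounded order. Hence for each $n_0$ the set $E$ is covered by disks of radii $\mathrm{const}\cdot|(f^n)'(w)|^{-1}$ around the points $w\in f^{-n}(z)$, $n\ge n_0$. This gives the first assertion.

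If $\delta_{\rm cr}<1$, then $\Xi_1$ is bounded on a large circle avoiding the critical orbits. So the length of the $n$-th preimage of this circle tends to $0$. These preimages enclose $J(f)$, which therefore has zero area. ∎

We will use two deeper results.

* For a geometrically finite rational map, the critical exponent equals the Hausdorff dimension of the Julia set [Mc1]. Together with Koebe's theorem, this shows that for $\delta>\delta_0$ the series $\Xi_\delta$ of $q$ is bounded on compact subsets of $J(q)\setminus\{1/2\}$.
* If no component of $K(f)$ containing a critical point is periodic, then $K(f)=J(f)$ is a Cantor set [QY], [KS].

## 3. Twisted renormalization near the parabolic map

### 3.1. A family of maps

Throughout, $T$ is a sufficiently large integer, and
$$N=\log T,\qquad A=300,\qquad m=\lfloor T/100\rfloor,\qquad M=A(m+2),\qquad p=T+M\le5T.$$
Choose $c_0=1/4+\epsilon^2$, $\epsilon>0$, so that the orbit $x_0=0$, $x_{n+1}=x_n^2+c_0$ satisfies $x_T=T^A$. Let $T_0$ be the first moment at which $x_n\ge10$, and let
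$$d_n=x_{n+1}-x_n=(x_n-1/2)^2+\epsilon^2.$$
Then $2^{T-T_0}\asymp N$, so that $T_0/T\to1$ and $\epsilon\to0$. The usual comparison with the flow $\dot x=(x-1/2)^2+\epsilon^2$ gives
$$\epsilon T\to\pi,\qquad \sum_{n\le T_0}d_n^{-1}\asymp\epsilon^{-3}.\tag{3.1}$$

Let $\Omega=\{|z|<3,\ \operatorname{Re}z<1/8\}$. Let $\mathcal S$ be the compact space of univalent maps $\psi:\Omega\to\mathbb C$ with $\psi(0)=0$ and $\psi'(0)=1$. Our parameter space $\mathcal P$ consists of the triples $(\psi,\ell,c)\in\mathcal S\times\mathbb C^2$ with
$$|\ell+2A\log T|\le N^{1/2},\qquad |c-c_0|\le\epsilon^3N^{-1/4}.$$
To such a triple we associate
$$\lambda=e^\ell,\qquad \phi(w)=\lambda^{-1}\psi(\lambda w),\qquad g(z)=\phi^{-1}(z^2+c).$$
The map $g$ is an even double branched covering onto $\lambda^{-1}\Omega$. All estimates below are uniform over $\mathcal P$.

We have $|\lambda|\le T^{-500}$. For $|\lambda z^2|\le1/100$, Koebe's theorem gives
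$$g(z)=(z^2+c)\big(1+O(\lambda(z^2+c))\big),\qquad g'(z)=2z\big(1+O(\lambda(z^2+c))\big).\tag{3.2}$$
In the region $3\le|z|\le|100\lambda|^{-1/2}$ we have $|z|^{3/2}\le|g(z)|\le C|z|^2$, so the errors in (3.2) are summable along orbits. Hence, if $z,\dots,g^{k-1}(z)$ lie in this region, then
$$\log\frac{z\,(g^k)'(z)}{g^k(z)}=k\log2+O(1).\tag{3.3}$$

### 3.2. Orbits near the parabolic point

Let $\Delta=\mathbb D_{1/50}(1/2)$. Write $\xi=z-1/2$, $\omega=1/\xi$ and $d(z)=g(z)-z$. In $\Delta$ we have $d(z)=\xi^2+\epsilon^2+O(\epsilon^3)$, and therefore
$$|\omega(g(z))-\omega(z)+1|\le1/10\qquad\text{for }5\epsilon\le|\xi|\le1/50.\tag{3.4}$$

**Lemma 3.1.** *Let $z_0,\dots,z_n$ be an orbit of $g$ with $z_k\in\Delta$ for $k<n$. For $1\le\beta\le2$ and $r\ge\epsilon$,*
$$\sum_{k<n,\ |\xi(z_k)|<r}|d(z_k)|^\beta\lesssim(1+\epsilon n)\,r^{2\beta-1}.$$
*Moreover, $d(z_n)=d(z_0)\,(g^n)'(z_0)\exp O(1+\epsilon n)$.*

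*Proof.* We claim that for $u\le1/50$ there are $O((1+\epsilon n)/u)$ moments $k<n$ with $|\xi(z_k)|\ge u$. This is trivial for $u\le20\epsilon$. For $u>20\epsilon$, estimate (3.4) applies during the $1/(10\epsilon)$ steps following such a moment. In each of them $\operatorname{Re}\omega$ drops by at least $0.9$, so only $O(1/u)$ of them have $|\omega|\le1/u$. The claim follows.

Since $|d|\lesssim|\xi|^2+\epsilon^2$, summation over dyadic $u$ between $\epsilon$ and $r$ gives the first estimate. The points with $|\xi|<\epsilon$ contribute $O(n\epsilon^{2\beta})$. The second estimate follows from the case $\beta=1$ and Taylor's formula $d(g(z))=g'(z)\,d(z)\,(1+O(d(z)))$. ∎

Using the principal square root, define two branches of $g^{-1}$ and a branch of $g^{-(m+2)}$:
$$s(w)=\sqrt{\phi(w)-c},\qquad a(w)=i\sqrt{c-\phi(w)},\qquad b=-s^{m+1}\circ a.$$

**Lemma 3.2.** *There is an absolute $k_0\ge200$ such that the following holds for $k_0\le k\le m$.*

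1. *If $|\omega(z)-k|\le2k/5$ and $0\le j\le m-k$, then $|\omega(s^j(z))-\omega(z)-j|\le j/10$ and $\log(s^j)'(z)=2\log\frac{k}{k+j}+O(1)$.*
2. *For $w\in\Omega$ we have $|\omega(s^k(a(w)))-k|\le k/10$.*
3. *The map $b$ is univalent on $\Omega$, $b(\Omega)\subset\mathbb D_{C/T}(-1/2)$, and $\log b'=-2\log T+O(1)$.*

*Proof.* In (1), induction with (3.4) shows that the backward orbit stays in the region $\operatorname{Re}\omega\ge120$, $|\omega|\le1.4m<1/(20\epsilon)$, and gives the first inequality. In this region $\log d=2\log\xi+O(1)$ and $|\arg\xi|<\pi/2$. The derivative estimate then follows from Lemma 3.1.

The set $a(\Omega)$ lies in $\{|z|<2,\ \operatorname{Im}z>1/3\}$. The map $w\mapsto\sqrt{w-1/4}$ takes the upper half-plane into itself, and its iterates converge to $1/2$ locally uniformly by the Denjoy–Wolff theorem. Near $1/2$ it increases $\omega$ by $1+o(1)$. So for $q$ in place of $g$, assertion (2) holds at some $k_0$ with error $k_0/20$. It then holds for $g$ at $k_0$ by continuity, and for larger $k$ by (1). Assertion (3) follows from (1) and (2). ∎

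### 3.3. The escaping critical orbit

Compare an orbit $z_n$ of $g$ with $x_n$ by writing $z_n=x_n+u_nd_n$. Since $d_{n+1}=(2x_n+d_n)d_n$, for $|z_n|\le200$ we have
$$u_{n+1}=\tau_nu_n+\frac{c-c_0+O(\lambda)}{d_{n+1}},\qquad \tau_n=\frac{2x_n+u_nd_n}{2x_n+d_n}.\tag{3.5}$$
Suppose that $|u_n|$ is less than a small absolute constant for $1\le n<T_0$. Then $g'(z_n)=(d_{n+1}/d_n)\exp O(d_n)$. Since $\sum_{n<T_0}d_n\le101$, this gives
$$\log(g^{T_0-1})'(z_1)=O(1).\tag{3.6}$$

**Lemma 3.3.** (1) *Every point of $i\mathbb R\cap\mathbb D_3$ leaves $\mathbb D_3$ within $T$ iterates of $g$.*

(2) *There is an absolute $\rho_0\in(0,1/16)$ such that for $z\in\mathbb D_{\rho_0}$,*
$$|g^{T_0}(z)-x_{T_0}|\le1,\qquad |(g^{T_0})'(z)|\asymp|z|,\qquad |g^n(z)|\le|\lambda|^{-1/3}\ \text{ for }n<T.$$
*Moreover, $\theta(z)=\log\big(g^T(z)/g^T(0)\big)$ is a univalent function of $z^2$ there, and*
$$|\theta(z)|\asymp|z\theta'(z)|\asymp N|z|^2.$$

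*Proof.* As long as $|u_n|\le1$, we have $|\tau_n|\le1$. So by (3.5) the total increase of $|u_n|$ up to time $T_0$ is $O(T\epsilon^{-2}\cdot\epsilon^3N^{-1/4})=O(N^{-1/4})$. The same holds when $x_n$ is replaced by any other nonnegative orbit of $z^2+c_0$, followed until it exceeds $10$. The second iterate of $z^2+c_0$ takes $i\mathbb R$ into $[c_0,\infty)$, and (1) follows.

In (2) we have $u_1=O(\rho_0^2)+o(1)$. For small $\rho_0$ this gives the first estimate, and (3.6) gives the second. By (3.2), $|g^n(z)|\le x_n^{1.1}\le|\lambda|^{-1/3}$ for $T_0\le n<T$. By (3.3), the derivative of $\theta$ with respect to $z^2$ has modulus $\asymp N$. After $\rho_0$ is reduced by an absolute factor, this derivative is nearly constant, which gives the last assertion. ∎

**Lemma 3.4.** *On $\mathbb D_{1/4}(-1/2)$ there is a branch $t$ of $(\lambda g^T)^{-1}$, continuous in the parameter, such that*
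$$t=c_0-\Gamma(c-c_0)+O(N^{-1/2}),\qquad \log t'=-\log N+O(1).$$
*Here $\Gamma\asymp\epsilon^{-3}$ is a positive number depending only on $T$.*

*Proof.* We pull back $z_{T+1}=w/\lambda$ by solving $z_n^2=\phi(z_{n+1})-c$. There is a bounded continuous branch of $\log\psi(w)$ on $\mathcal S\times\mathbb D_{1/4}(-1/2)$. So we can take
$$\log z_T=\tfrac12(\log\psi(w)-\ell)+o(1)=\log x_T+O(N^{1/2}).$$
For $T_0\le n<T$ take
$$\log z_n=\tfrac12\log z_{n+1}+\tfrac12\log(1-c_0/z_{n+1})+O(\epsilon^3).$$
The $x_n$ satisfy this recursion with no error term. Put $e_n=|\log z_n-\log x_n|$. While $e_{n+1}\le\frac12\log x_{n+1}$, we get
$$e_n\le\tfrac12e_{n+1}\big(1+O(x_{n+1}^{-1/2})\big)+O(\epsilon^3).$$
Since $\log x_n\asymp2^{n-T}N$, induction gives $e_n\lesssim2^{n-T}N^{1/2}$. In particular $u_{T_0}=O(N^{-1/2})$.

For $1\le n<T_0$ take $z_n=s(z_{n+1})$, and let $t(w)=z_1$. By (3.5),
$$u_n=u_{T_0}\prod_{k=n}^{T_0-1}\tau_k^{-1}-\sum_{j=n}^{T_0-1}\frac{c-c_0+O(\lambda)}{d_{j+1}}\prod_{k=n}^{j}\tau_k^{-1}.$$
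Here $\tau_k=\tau_k^0(1+O(u_kd_k))$, where $\tau_k^0=2x_k/(2x_k+d_k)$. Products of the $\tau^0_k$ over subintervals of $[1,T_0)$ are $\asymp1$. Also $|\tau_n|\gtrsim1$ a priori, because $\operatorname{Re}z_n\ge0$. By (3.1) and downward induction, $u_n=O(N^{-1/4})$ for all $n$. Consequently, replacing $\tau_k$ by $\tau_k^0$ changes the products by factors $1+O(N^{-1/4})$. This gives the first formula, with
$$\Gamma=d_1\sum_{j=1}^{T_0-1}d_{j+1}^{-1}\prod_{k=1}^j(\tau_k^0)^{-1}.$$
The second follows from (3.3), (3.6) and the identity $\frac{d}{dw}\log z_T=\frac{\psi'(w)}{2(\psi(w)-\lambda c)}$. ∎

### 3.4. The fixed point

**Lemma 3.5.** *There is a parameter in $\mathcal P$ such that, on the whole domain of $g$,*
$$g(\lambda z)=t\circ b^A(\lambda g(z)).\tag{3.7}$$

*Proof.* The map $\Theta=\phi\circ t\circ b^A-c$ is univalent on $\Omega$. By Lemmas 3.2 and 3.4,
$$\log\Theta'(0)=-2A\log T-\log N+O(1),\qquad \Theta(0)=-\Gamma(c-c_0)+O(N^{-1/2}).$$
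Hence
$$(\psi,\ell,c)\mapsto\left(\frac{\Theta-\Theta(0)}{\Theta'(0)},\ \log\Theta'(0),\ c+\frac{\Theta(0)+\lambda^2c}{\Gamma}\right)$$
is a continuous map of $\mathcal P$ into itself.

The space $\mathcal S$ is a retract of the convex set of all normalized holomorphic functions. To see this, transfer it to the unit disk and send $\psi$ to $\psi(rz)/r$, where $r\le1$ is the radius of univalence of $\psi$. This radius is continuous by Hurwitz's theorem. So the Schauder–Tychonoff theorem provides a fixed point in $\mathcal P$.

At the fixed point, $\Theta=\lambda\psi-\lambda^2c$. If $w=\lambda g(z)$, then $\psi(w)=\lambda(z^2+c)$. Thus $(\lambda z)^2=\Theta(w)$, which is (3.7). ∎

From now on $g$ is the map given by Lemma 3.5. Let $B=\mathbb D_{1/8}(-1/2)$ and $y=b^A(\lambda g(0))$, so that $g(0)=t(y)$. Define Jordan domains
$$Z=g^{-1}(t(B)),\qquad V=\lambda^{-1}Z,\qquad U=g^{-1}(V),\qquad W=g^T(Z).$$
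By Lemma 3.4 and Koebe's theorem, $Z$, $V$ and $U$ have sizes $N^{-1/2}$, $|\lambda|^{-1}N^{-1/2}$ and $|\lambda|^{-1/2}N^{-1/4}$ respectively. The map $\lambda g:W\to B$ is conformal, and
$$|z|\asymp|\lambda|^{-1/2},\qquad|\lambda zg'(z)|\asymp1\qquad\text{on }W.\tag{3.8}$$
So $\overline U$ and $\overline W$ are disjoint subsets of the disk $V'=\mathbb D_{T^{-1/2}/|\lambda|}$, and $V'\Subset V$. By Lemma 3.3, $g^n(\mathbb D_{\rho_0})\subset U$ for $n<T$.

The map $H=\lambda g^{T+1}:Z\to B$ is a double branched covering. By Koebe's theorem and (3.7),
$$|zH'(z)|\asymp|H(z)-y|\asymp N|z|^2,\qquad H(\lambda z)=b^A(\lambda g(z)).\tag{3.9}$$

Let $Y$ be the component of $(g|U)^{-M}(V')$ containing $b^A(\Omega)$. It is a Jordan domain, since the critical orbit of $g|U$ avoids $\partial V'$.

**Lemma 3.6.** *We have $Y\subset b(\Omega)$. The set $P=\{z\in V:H(\lambda z)\in Y\}$ satisfies $U\cup W\subset P\Subset V'$. The map*
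$$h:P\to V',\qquad h(z)=g^M(H(\lambda z)),$$
*is proper and coincides with $\lambda g$ on $U\cup W$.*

*Proof.* By Lemma 3.3 and (3.2), points of the imaginary axis and points with $|z|\ge3$ leave $U$ within $2T$ iterates. Since $M-m-2>2T$, the component $Y_1$ of $(g|U)^{-(M-m-2)}(V')$ containing $b^{A-1}(\Omega)$ lies in $\{|z|<3,\ \operatorname{Re}z<0\}\subset\Omega$. As $b$ is a branch of $g^{-(m+2)}$ on $\Omega$, we get $Y=b(Y_1)$.

Thus $\operatorname{diam}Y\lesssim T^{-2}$, and (3.9) gives $|z|\lesssim T^{-1}/|\lambda|$ on $P$. Hence $P\Subset V'$. The map $h$ is a composition of proper maps. The remaining assertions follow from the identity in (3.9). ∎

## 4. Recursive estimate

Fix $\delta\in(\delta_0,2)$. A *weight* is a finitely supported function $\mu:V\to[0,\infty)$, which we also regard as a measure. For $\alpha>0$ let
$$\gamma=e^{-\alpha/T},\qquad\Lambda=e^{5\alpha}\ge\gamma^{-p}.$$
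We call $\mu$ *admissible with source $\sigma$*, where $\sigma$ is another weight, if every point of the support of $\mu$ eventually leaves $U$ under $g$, and
$$\begin{aligned}
&\text{(W1)}& |g'(z)|^\delta\mu(z)&\le\gamma\,\mu(g(z)), && z\in U,\\
&\text{(W2)}& |\lambda g'(z)|^\delta\mu(z)&\le\Lambda\,\mu(\lambda g(z))+\sigma(z), && z\in W,\\
&\text{(W3)}& |\lambda|^\delta\mu(z)&\le\Lambda\,\mu(\lambda z)+\sigma(z), && z\in V\setminus(U\cup W),\\
&\text{(W4)}& \mu(\lambda z)&\le|\lambda|^\delta\mu(z)+\sigma(z), && z\in V.
\end{aligned}$$
In §5 such weights will arise from truncated Poincaré series.

**Proposition 4.1.** *There is $\alpha=\alpha(\delta)>0$ such that, for large $T$, every admissible weight satisfies $\mu(V)\le C_T\,\sigma(V)$.*

We write
$$X=\mu(\mathbb D_3),\qquad \nu(z)=|z|^{-\delta}\mu(z)\ \ (z\ne0),\qquad|\sigma|=\sigma(V).$$
The first lemma shows that the cusp carries little weight. Let $\Pi=\{\operatorname{Re}\omega<-100\}$, an attracting petal of $q$.

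**Lemma 4.2.** *If $\alpha$ exceeds an absolute constant, then*
$$\mu(\mathbb D_r(1/2))\lesssim r^{2\delta-1}X\qquad\text{for }\epsilon\le r\le2.$$
*Moreover, $\mu(E)\lesssim e^{-\alpha/20}X$ for compact $E\subset\Pi$ and $T\ge T(E)$.*

*Proof.* We may assume $r\le1/50$. A point of the support in $\Delta$ eventually lands at some $x\in g(\Delta)\setminus\Delta$, where $|d(x)|\asymp1$. Since $g|\Delta$ is injective, $x$ has a single backward orbit $x_{-1},x_{-2},\dots$ in $\Delta$. By (W1) and Lemma 3.1, for every $E\subset\Delta$,
$$\mu(E)\le\sum_x\mu(x)\sum_{n:\ x_{-n}\in E}\gamma^nC^{1+\epsilon n}|d(x_{-n})|^\delta .$$
If $E\subset\mathbb D_r(1/2)$, the terms of the inner sum with $lT\le n<(l+1)T$ add up to at most $e^{-\alpha l}C^{l+1}r^{2\delta-1}$, again by Lemma 3.1. Summation over $l\ge0$ gives the first estimate.

If $E\subset\Pi$ is compact, (3.4) shows that only $n\ge T/20$ occur. This gives the second estimate. ∎

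The next lemma is the only place where we need $\delta>\delta_0$, rather than $\delta>1$.

**Lemma 4.3.** *There is $\alpha=\alpha(\delta)$, large enough for Lemma 4.2, such that for large $T$,*
$$X\lesssim\mu(\mathbb D_{20}\setminus\mathbb D_3)+\mu(\mathbb D_{\rho_0}).$$

*Proof.* Otherwise there is a sequence of admissible weights with $\alpha\to\infty$, $T\to\infty$ and $X=1$, for which the right-hand side tends to $0$. Let $\mu_\infty$ be a weak limit of their restrictions to $\mathbb D_{20}$. It is a probability measure on $\overline{\mathbb D}_3$. Since $g\to q$, condition (W1) gives
$$\int u\,d\mu_\infty\le\int\sum_{q(z)=w}u(z)|q'(z)|^{-\delta}\,d\mu_\infty(w)\tag{4.1}$$
for continuous $u\ge0$ with compact support in $\mathbb D_4\setminus\{0\}$. Hence (4.1) holds for all Borel $u\ge0$ on that set.

The measure $\mu_\infty$ vanishes on $\mathbb D_{\rho_0}$. By Lemma 4.2 it also vanishes on $\Pi\cup\{1/2\}$. By (4.1), preimages of null sets are null. So $\mu_\infty$ gives no mass to the Fatou set of $q$ or to the preimages of $1/2$. By the Leau–Fatou theorem, every other point visits $E=J(q)\setminus\Delta$ infinitely often. However, (4.1) and §2.2 give
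$$\sum_n\mu_\infty(q^{-n}(E))\le\int_E\Xi_\delta\,d\mu_\infty<\infty.$$
The Borel–Cantelli lemma yields $\mu_\infty=0$, a contradiction. ∎

We fix this $\alpha$. From now on $\Lambda$ is absorbed in the constants.

**Lemma 4.4.** *Let $Z\subset G\subset\mathbb D_{1/16}$ and $U_G=(\lambda g)^{-1}(G)$. Then*
$$\nu(V\setminus U_G)+\nu(Z\setminus\lambda U_G)\lesssim X+\nu(\mathbb D_{1/16}\setminus G)+C_T|\sigma|.$$

*Proof.* Let $y_i=b^i(\lambda g(0))$. Put $B_0=\mathbb D_{1/16}$ and $B_i=B$ for $i\ge1$, and define
$$\Sigma_i=\sum_{x\in B_i\setminus b^i(G)}|x-y_i|^{-\delta}\mu(x).$$
By (W2) and (3.8), $\nu(W)\lesssim X+C_T|\sigma|$. By (W3), therefore,
$$\nu(V\setminus U_G)\lesssim X+\nu(Z\setminus\lambda U_G)+C_T|\sigma|.$$
By (3.9), $H$ maps $Z\setminus\lambda U_G$ two-to-one onto $B\setminus b^A(G)$. Apply (W1) $T$ times and (W2) once, and use the estimate in (3.9). We get
$$\nu(Z\setminus\lambda U_G)\lesssim\Sigma_A+C_T|\sigma|.$$
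Also $\Sigma_0\asymp\nu(\mathbb D_{1/16}\setminus G)$. Since $A$ is an absolute constant, it remains to prove that $\Sigma_{i+1}\lesssim\Sigma_i+X$.

By (W1) and Koebe's theorem, the points of $b(B_i)$ contribute $O(\Sigma_i)$ to $\Sigma_{i+1}$. To treat the other points, let $z_k=s^k(a(y_i))$. The map $g$ has bounded distortion on $B$ and takes $y_{i+1}$ to $z_m$. By Lemma 3.2, it takes $B\setminus b(B_i)$ into an annulus $C^{-1}m^{-2}\le|z-z_m|\le1$. We claim that
$$r^{-\delta}\mu(\mathbb D_r(z_m))\lesssim\big(r^{\delta-1}+(m^2r)^{1-\delta}\big)X\qquad\text{for }C^{-1}m^{-2}\le r\le1.\tag{4.2}$$
For $r\gtrsim1/m$ this is Lemma 4.2. For smaller $r$, Lemma 3.2 and Koebe's theorem provide $k\in[k_0,m]$ with $k\asymp m^2r$ and
$$\mathbb D_r(z_m)\subset s^{m-k}\big(\mathbb D_{1/(10k)}(z_k)\big).$$
On the latter disk $|(s^{m-k})'|\asymp(k/m)^2$. By (W1) and Lemma 4.2,
$$\mu(\mathbb D_r(z_m))\lesssim(k/m)^{2\delta}k^{1-2\delta}X\asymp r^\delta k^{1-\delta}X,$$
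which proves (4.2). Since $\delta>1$, the sum of (4.2) over dyadic $r$ is $O(X)$. ∎

*Proof of Proposition 4.1.* Let $S=\nu(V\setminus U)$ and $I=\nu(\mathbb D_{1/16}\setminus Z)$.

Consider the points of $U\setminus\mathbb D_3$ that leave $U$ at time $k$. At most $2^k$ of them land at a given point. By (3.3) and (W1), their total $\nu$-weight is $O(2^{k(1-\delta)}S)$. For points of $\mathbb D_{200}$ we have $2^k\gtrsim N$. Thus
$$\nu(V\setminus\mathbb D_3)\lesssim S,\qquad\mu(\mathbb D_{200}\setminus\mathbb D_3)\lesssim N^{1-\delta}S.\tag{4.3}$$
Lemma 4.4 with $G=Z$ reads
$$S+\nu(Z\setminus\lambda U)\lesssim X+I+C_T|\sigma|.\tag{4.4}$$

Next we bound $I$. For $z\in\mathbb D_{\rho_0}\setminus Z$, Lemma 3.3 and (W1) give $|\theta(z)|\gtrsim1$ and
$$\nu(z)\le|z\theta'(z)|^{-\delta}\nu(g^T(z))\lesssim|\theta(z)|^{-\delta}\nu(g^T(z)).$$
The point $x=g^T(z)$ determines $\theta(z)$ modulo $2\pi i$, and $\theta$ is at most two-to-one. Summing over the possible values of $\theta$, we obtain
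$$I\lesssim X+\sum_{x\in V\setminus\mathbb D_3}\Big(1+\Big|\log\Big|\frac{x}{g^T(0)}\Big|\Big|\Big)^{1-\delta}\nu(x).$$
Take $G=\mathbb D_\rho$, with $\rho$ small but independent of $T$. On $U_G$ we have $|x|\lesssim(\rho/|\lambda|)^{1/2}$, so by (3.8) the coefficient of $\nu(x)$ is $O(|\log\rho|^{1-\delta})$. Outside $U_G$ we use Lemma 4.4. Together with (4.3), this gives
$$I\lesssim|\log\rho|^{1-\delta}S+\rho^{-\delta}X+C_T|\sigma|.$$
Insert this in (4.4) and fix $\rho=\rho(\delta)$ so small that the term with $S$ is absorbed on the left. We conclude that
$$S+\nu(\mathbb D_{1/16}\setminus\lambda U)\lesssim X+C_T|\sigma|.\tag{4.5}$$

Finally, let $0<r<\rho_0$. Applying (W1) $T_0$ times, and using Lemma 3.3 and (4.3), we get
$$\mu(\mathbb D_{\rho_0}\setminus\mathbb D_r)\lesssim r^{-\delta}N^{1-\delta}S.$$
Clearly $\mu(\mathbb D_r\setminus\lambda U)\le r^\delta\nu(\mathbb D_{1/16}\setminus\lambda U)$. By (W4) and (4.3),
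$$\mu(\lambda U)\le|\lambda|^\delta\mu(U)+|\sigma|\lesssim|\lambda|^{\delta/2}(X+S)+|\sigma|.$$
Combining these bounds with Lemma 4.3, (4.3) and (4.5), we arrive at
$$X\le C\big(r^\delta+r^{-\delta}N^{1-\delta}+|\lambda|^{\delta/2}\big)X+r^{-\delta}C_T|\sigma|.$$
Choose $r$ small and then $T$ large, so that the coefficient of $X$ is less than $1/2$. Then $X\le C_T|\sigma|$, and (4.3) and (4.5) bound the rest of $\mu(V)$. ∎

## 5. Construction of the polynomial

We now fix $T$ for which Proposition 4.1 holds. In the rest of the paper constants may depend on $T$.

### 5.1. The spiral

Choose translations $\chi_j$, $-p\le j<p$, such that the sets $\chi_j(\overline V)$ are pairwise disjoint. Define further affine charts by
$$\chi_{j+p}(z)=\chi_j(\lambda z),\qquad j\ge0.$$
Let $W_0=(\lambda g|W)^{-1}(Y)\Subset W$. Define a holomorphic map $F$ on
$$\mathcal D=\bigcup_{-p\le j<p}\chi_j(U)\ \cup\bigcup_{T\le j<p}\chi_j(W_0)$$
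by the rules
$$F\circ\chi_j=\chi_{j+1}\circ g\ \text{ on }U,\qquad F\circ\chi_j=\chi_{j+1-p}\circ(\lambda g)\ \text{ on }W_0.$$
Let $K(F)$ be the set of points whose orbits stay in $\mathcal D$.

**Lemma 5.1.** *For every $j\ge p$ there is $n_j$ such that $F^{n_j}\circ\chi_j=\chi_{j+1-p}\circ h$ on $P$. In particular,*
$$F^{n_j}\circ\chi_j=\chi_{j+1}\circ g\ \text{ on }U,\qquad F^{n_j}\circ\chi_j=\chi_{j+1-p}\circ(\lambda g)\ \text{ on }W.$$
*Moreover, $n_j\to\infty$.*

*Proof.* We argue by induction on $j$. Let $i=j-p$ and $z\in P$. Then $\chi_j(z)=\chi_i(\lambda z)$. Apply $g$ $T$ times, which brings us to the point $g^T(\lambda z)\in W_0$ in the chart $i+T$. Since $T\le i+T<j$, we may apply $\lambda g$. We arrive at $H(\lambda z)\in Y$ in the chart $i+T+1-p\ge-p$. Then $M$ more applications of $g$ bring us to $h(z)$ in the chart $i+1$.

Each of these steps starts in a chart of index less than $j$, so it is an iterate of $F$. The displayed formulas follow from Lemma 3.6. Finally, $n_j>n_{j-p}$ for $j\ge2p$. ∎

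It follows that the critical points $\chi_j(0)$ with $j\ge0$ belong to $K(F)$. The other critical points of $F$ leave $\mathcal D$ through the finite set
$$\mathcal C=\{\chi_j(g^T(0)):\ T-p\le j<T\},$$
which is disjoint from $\overline{\mathcal D}$.

For $x\notin\mathcal D\cup\mathcal C$ and $z\in V$, put
$$\mu_j^x(z)=|(F^n\circ\chi_j)'(z)|^{-\delta}\quad\text{if }F^n(\chi_j(z))=x\text{ for some }n\ge0,$$
and $\mu_j^x(z)=0$ otherwise. The number $n$ is unique, because $x\notin\mathcal D$.

**Lemma 5.2.** $\displaystyle\sum_{j\ge-p}\gamma^{-j}\mu_j^x(V)\lesssim1+\operatorname{dist}(x,\mathcal C)^{-\delta/2}.$

*Proof.* Let $\mu_j$ be the truncation of $\mu_j^x$ to $n\le n_*$. Only finitely many preimages of $x$ are involved, and none of them is a critical point. So $\mu_j=0$ for large $j$, and $\mu=\sum_j\gamma^{-j}\mu_j$ is a weight. We check that it is admissible.

By the definition of $F$ and Lemma 5.1, for all $j$,
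$$|g'(z)|^\delta\mu_j(z)\le\mu_{j+1}(g(z)),\qquad z\in U.$$
This gives (W1). It also shows that no point of the support stays in $U$ forever.

Likewise, $|\lambda g'(z)|^\delta\mu_j(z)\le\mu_{j+1-p}(\lambda g(z))$ for $z\in W$, unless $j<p$ and $\chi_j(z)\notin\mathcal D$. By the definition of the charts,
$$|\lambda|^\delta\mu_{j+p}(z)=\mu_j(\lambda z),\qquad j\ge0,\ z\in V.\tag{5.1}$$
If $\chi_j(z)\notin\mathcal D$, then $\mu_j(z)$ vanishes unless $\chi_j(z)=x$. So (W2) and (W3) hold with a source of bounded mass.

By (5.1), the only terms on the left of (W4) that require a source are $\mu_j(\lambda z)$ with $j<0$. For such $j$, the map $F^T$ takes $\chi_j(Z)$ onto $\chi_{j+T}(W)$, which is disjoint from $\mathcal D$. It does so with degree two, and its critical value lies in $\mathcal C$. Hence these terms have total mass $O(\operatorname{dist}(x,\mathcal C)^{-\delta/2})$.

Apply Proposition 4.1 and let $n_*\to\infty$. ∎

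In particular, the Poincaré series of $F$ at $x$ is bounded as $x$ ranges over a compact set disjoint from $\mathcal D\cup\mathcal C$.

The map $F$ extends holomorphically to a neighborhood of $\overline{\mathcal D}$, with no critical points on $\partial\mathcal D$.

**Lemma 5.3.** *Every component of $\partial\mathcal D$ is mapped by an iterate of $F$ outside $\overline{\mathcal D}$, with all intermediate images contained in $\mathcal D$.*

*Proof.* For $j<p-1$, the curve $\chi_j(\partial U)$ is mapped onto $\chi_{j+1}(\partial V)$. The curve $\chi_{p-1}(\partial U)$ is mapped onto $\chi_0(\partial Z)$, and after $T$ more steps onto $\chi_T(\partial W)$. The curve $\chi_j(\partial W_0)$ is mapped onto $\chi_{j+1-p}(\partial Y)$, and after $M$ more steps onto $\chi_{j+1-T}(\partial V')$. All the final curves lie outside $\overline{\mathcal D}$, and the intermediate ones lie in copies of $U$. ∎

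### 5.2. Almost conformal extension

By Lemma 5.3, $F(\partial\mathcal D)$ has a compact neighborhood $O$ whose points leave $\overline{\mathcal D}$ in bounded time. We can choose it so that the union $O^*$ of these finite orbits is compact and disjoint from $\partial\mathcal D$.

Enlarge $\mathcal D$ to a union $\mathcal D^+\Supset\mathcal D$ of Jordan domains with disjoint closures. Take the collar $\mathcal N=\overline{\mathcal D^+}\setminus\mathcal D$ so thin that:

* $F'\ne0$ on $\mathcal N$;
* the $2\eta$-neighborhood of $F(\mathcal N)$ lies in $O$, for some $\eta\in(0,1)$;
* $\mathcal N$ avoids $O^*$, $\mathcal C$ and the circles $\chi_j(\partial V')$, $j<p$.

Fix a closed disk $Q$ disjoint from $\overline{\mathcal D^+}$, from $O^*$ and from all $\chi_j(\overline V)$.

By Hilbert's lemniscate theorem there is a polynomial $L$ with $|L|<1$ on $\overline{\mathcal D}$ and $|L|>1$ outside $\mathcal D^+$. Multiplying $L$ by a constant close to $1$, we may assume that for some $r>1$ the band $\{1/r\le|L|\le r\}$ lies in $\mathcal D^+\setminus\overline{\mathcal D}$ and contains no critical point of $L$. Let $\zeta:\mathbb C\to[0,1]$ be smooth, equal to $0$ near $\overline{\mathcal D}$ and to $1$ near $\{|L|\ge1/r\}$.

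By Runge's theorem, choose a polynomial $R$ that is $C^1$-close to $F$ on $\overline{\mathcal D^+}$. Then choose a large $n$ and let
$$\tilde f=(1-\zeta)F+\zeta\,(R+L^n).$$
On the set $\{0<\zeta<1\}$ this map is $C^1$-close to $F$. So with suitable choices $\tilde f$ is $\kappa$-quasiregular and $|R-F|<\eta$ on $\mathcal N$.

The points outside $\mathcal D$ fall into three classes.

(a) *Points with $|L|>r$.* They tend to infinity. After one step their orbits stay outside a fixed disk containing all the bounded sets introduced above.

(b) *Points with $|L|^n<\eta$.* They lie in $\mathcal N$ and are mapped into $O$. Their orbits then follow $F$ until they reach a point of $O^*$ of class (a). This class contains all points at which $\tilde f$ is not holomorphic.

(c) *The remaining points.* They lie in the band. There $|\tilde f'|=|R'+nL^nL'/L|\ge n/C'$, with $C'$ independent of $n$.

Every orbit visits class (b) at most once. Pulling back the standard complex structure from a neighborhood of infinity, we therefore obtain an invariant structure with dilatation at most $\kappa$, as in [Sh1]. So there is a $\kappa$-quasiconformal homeomorphism $\Phi:\mathbb C\to\mathbb C$ for which
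$$f_{\delta,\kappa}=\Phi\circ\tilde f\circ\Phi^{-1}$$
is a polynomial.

*Proof of Theorem 1.2.* Points of classes (a) and (b) never enter $Q$ at positive times. Neither do the critical points of $\tilde f$. Hence all branches of $\tilde f^{-k}$ are conformal on the interior of $Q$.

Let $x$ be the center of $Q$. A backward orbit of $x$ is a concatenation of blocks, each consisting of one step to a point of class (c) followed by a possibly trivial backward orbit of $F$. A point has at most $n\deg L$ preimages of class (c). By Lemma 5.2, the Poincaré series of $F$ is bounded on $\mathcal N$. So the total weight, at exponent $\delta$, of the blocks issuing from any point is at most $C''n^{1-\delta}$, with $C''$ independent of $n$. We take $n$ so large that this is less than $1/2$. Then the Poincaré series of $\tilde f$ at $x$ converges.

Let $Q_i$ be the components of the iterated preimages of the concentric disk of half the radius. By Koebe's theorem, $\sum(\operatorname{diam}Q_i)^\delta<\infty$. On bounded sets $\Phi$ is Hölder with exponent $1/\kappa$, so $\sum(\operatorname{diam}\Phi(Q_i))^{\kappa\delta}<\infty$. By the Schwarz lemma, the series $\Xi_{\kappa\delta}$ of $f_{\delta,\kappa}$ converges at $\Phi(x)$. ∎

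## 6. Lebesgue measure of the Julia set

The factor $\gamma^{-j}$ in Lemma 5.2 shows that few points escape from the deep levels of the spiral.

**Lemma 6.1.** *Let $E_j=\{z\in V:\chi_j(z)\notin K(F)\}$. Then $\operatorname{area}E_j\lesssim\gamma^{2j/\delta}$. In particular, $\operatorname{area}K(F)>0$.*

*Proof.* Classify the points of $E_j$ by the point $x$ at which they leave $\mathcal D$. It ranges over the bounded set $\mathcal E=\bigcup_{i<p}\chi_i(V)\setminus\mathcal D$. Change variables, and use $2/\delta>1$ and Lemma 5.2:
$$\begin{aligned}\operatorname{area}E_j&=\int_{\mathcal E}\sum_{z\in V}\mu_j^x(z)^{2/\delta}\,d\operatorname{area}(x)\le\int_{\mathcal E}\mu_j^x(V)^{2/\delta}\,d\operatorname{area}(x)\\&\lesssim\gamma^{2j/\delta}\int_{\mathcal E}\big(1+\operatorname{dist}(x,\mathcal C)^{-1}\big)\,d\operatorname{area}(x).\end{aligned}$$
The last integral is finite. Since $\gamma<1$, we have $\operatorname{area}E_j<\operatorname{area}V$ for large $j$. ∎

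It remains to exclude bounded Fatou components. Let $\tilde K$ be the set of points with bounded $\tilde f$-orbit.

**Lemma 6.2.** *For $j\ge0$, no continuum in $\tilde K$ meets both $\chi_j(\mathbb D_3)$ and $\chi_j(\partial V')$.*

*Proof.* For $j<p$, the circle $\chi_j(\partial V')$ is of class (a), so it avoids $\tilde K$.

Suppose that such a continuum exists for some $j\ge p$. Since $\mathbb D_3\subset P\Subset V'$, it has a subcontinuum in $\chi_j(\overline P)$ that meets both $\chi_j(\mathbb D_3)$ and $\chi_j(\partial P)$. By Lemma 5.1 and continuity,
$$\tilde f^{\,n_j}\circ\chi_j=\chi_{j+1-p}\circ h\quad\text{on }\overline P.$$
By Lemma 3.6, $h(\partial P)\subset\partial V'$ and $h(\mathbb D_3)=\lambda g(\mathbb D_3)\subset\mathbb D_3$. So the image of the subcontinuum violates the assertion for the index $j+1-p$. The lemma follows by induction. ∎

*Proof of Theorem 1.3.* Let $f=f_{\delta,\kappa}$. The only critical points of $\tilde f$ in $\tilde K$ are $\chi_j(0)$, $0\le j<p$. Since $\chi_j(0)=\chi_{j+kp}(0)$, Lemma 6.2 confines the component of $\tilde K$ through this point to $\chi_{j+kp}(V')$ for every $k\ge0$. These disks shrink to a point.

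Thus every component of $K(f)$ that contains a critical point is a singleton. It cannot be periodic, because a periodic critical point is interior to $K(f)$. By §2.2, $J(f)=K(f)$ is a Cantor set. It contains $\Phi(K(F))$. This set has positive area by Lemma 6.1, since quasiconformal maps and their inverses preserve null sets. ∎
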